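# Unbounded polyharmonic functions at conical points: the sharp range of dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maz'ya asked whether variational solutions of the Dirichlet problem for $(-\Delta)^m$ are bounded near a conical point when $m>2$ and $n\ge 2m+3$. We answer this for every $(m,n)$ by an explicit necessary and sufficient condition, and we find the optimal blow-up rate. For example, $\Delta^3$ has unbounded solutions at conical points exactly when $n\ge31$. We also construct unbounded solutions in Lipschitz domains, for $\Delta^2$ when $n\geq 10$, and we disprove the Wiener test in its last undecided case, $m=2$, $n=8$.

## 1. Introduction

Let $m\ge2$ and $n>2m$. Put $s=n-2m$, $\sigma=s/2$ and $S=\mathbb S^{n-1}$. For a bounded domain $\Omega\subset\mathbb R^n$ consider
$$(-\Delta)^m u=f,\qquad u\in H_0^m(\Omega),\quad f\in C_0^\infty(\Omega).\tag{1}$$
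We say that $\Omega$ has a *conical point* at $0$ if $\Omega\cap B_1=\{r\theta:0<r<1,\ \theta\in\omega\}$, where $\omega\subset S$ is a smooth domain with $\overline\omega\ne S$.

### Previous results

* **Arbitrary domains, low dimensions.** If $m=2$, $n=5,6,7$, or $m\ge3$, $n=2m+1,2m+2$, Maz'ya proved that solutions of (1) are bounded; see [10, 11]. He also proved the Wiener test in these cases: all solutions tend to zero at $0\in\partial\Omega$ if and only if
$$\int_0^1\operatorname{cap}_m(\overline{B_\rho}\setminus\Omega)\,\rho^{2m-n-1}\,d\rho=\infty.\tag{2}$$
* **Conical points.** Solutions are bounded for $m=2$ in all dimensions (Maz'ya–Plamenevskii [13]). They are Hölder continuous for $n=2m+3,2m+4$ (Kozlov [7]). Maz'ya and Nazarov [12] found unbounded solutions in cones for other operators, whose fundamental solutions change sign.
* **Lipschitz domains.** Unbounded derivatives were known to occur; see [1]. Shen [14] proved boundary estimates for $\Delta^2$ with $n\ge8$, but these do not give boundedness of $u$.
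* **Arbitrary domains, high dimensions.** Li [9] recently disproved boundedness and the Wiener test for $m=2$, $n\ge9$ and for $m\ge3$, $n\ge2m+3$. His domains have infinitely many holes accumulating at a point, so they are neither conical nor Lipschitz. He left the case $m=2$, $n=8$ open.

Problem 5 of Maz'ya's ICM lecture [11] asks whether solutions of (1) are bounded when $m>2$, $n\ge2m+3$ and the boundary has a conic singularity. Problem 2 there asks whether the Wiener test holds outside the dimensions in the first item.

### New results

Define
$$\Theta(m,n)=\sup_{\xi>0}\ \sum_{j=0}^{m-1}\Big(\arctan\frac{s+2j}{\xi}-\arctan\frac{2j}{\xi}\Big),\tag{3}$$
and write $u^*(r)=\sup\{|u(x)|:x\in\Omega,\ r/4<|x|<2r\}$.

**Theorem A.** Solutions of (1) are bounded near every conical point if and only if $\Theta(m,n)\le\pi$. More precisely:

1. If $\Theta\le\pi$, then $u=O(|x|^\alpha)$ at every conical point, with $\alpha>0$ depending on the cone.
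2. If $\Theta>\pi$, let $\kappa\in(0,\sigma)$ be the number defined in (10). Then $u=O(|x|^{-\kappa})$ at every conical point. Conversely, for each $\kappa'<\kappa$ there are a bounded domain, smooth except for a conical point at $0$, and $f\ge0$ such that $u^*(r)\ge cr^{-\kappa'}$ for all small $r$, with $c>0$.

**Corollary.** For each $m\ge3$ there is an integer $s_m\ge5$, nonincreasing in $m$, such that unbounded solutions occur at conical points exactly when $n\ge2m+s_m$. We have $s_3=25$, $s_m=5$ for $m\ge29$, and
$$s_4\le14,\quad s_5\le10,\quad s_6\le9,\quad s_7\le8,\quad s_9\le7,\quad s_{13}\le6.$$
For fixed $m\geq 3$, $\kappa=\frac n2\big(1-\sin\frac\pi m\big)+O(1)$ as $n\to\infty$.

**Theorem B.** Let $m=2$, $n\ge10$, or $m\ge3$, $n\ge2m+4$. There are a bounded Lipschitz domain, $f\ge0$ and $c,\gamma>0$ such that the solution of (1) satisfies $u^*(r)\ge cr^{-\gamma}$ for all small $r$. If $\Theta(m,n-1)>\pi$, the domain can be chosen to coincide near $0$ with the cone above a Lipschitz graph.

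**Theorem C.** Let $m=2$, $n=8$. There are a bounded domain satisfying (2) and a solution of (1) with $\liminf_{x\to0}u<0<\limsup_{x\to0}u$.

With [9, 10], Theorem C shows that for $n>2m$ the Wiener test holds exactly in Maz'ya's dimensions. We do not decide whether solutions are always *bounded* when $m=2$, $n=8$.

### Method

Bez, Machihara and Ozawa [2] isolate the radial and spherical contributions to the Rellich form and compare them using spherical harmonics. The radial mode is extremal, and all other modes are strictly better (see also Evans–Lewis [4]).

We make a similar comparison at complex homogeneities, for the *argument* of the symbol instead of its size. As long as the radial argument is at most $\pi$, no cone carries a singular solution. Where it equals $\pi$, the radial mode solves $(-\Delta)^mu+V|x|^{-2m}u=0$ with a constant $V>0$. We imitate this Rellich potential by many thin conical holes, using the "strange term" of Marchenko–Khruslov and Cioranescu–Murat [3].

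Theorems B and C also use the potential of a perforated sphere, as in Li [9].

## 2. Exponents

If $Y_k$ is a spherical harmonic of degree $k$, then $-\Delta(r^\lambda Y_k)=(k-\lambda)(k+\lambda+n-2)r^{\lambda-2}Y_k$. Iterating,
$$(-\Delta)^m(r^{z-\sigma}Y_k)=P_k(z)\,r^{z-\sigma-2m}Y_k,\qquad P_k(z)=\prod_{j=0}^{m-1}\big((\sigma+2j+k)^2-z^2\big).\tag{4}$$
For $m=2$, $P_0(0)$ is the Rellich constant and $P_1(0)$ is the improved constant for functions with zero spherical means discussed in [2].

Let $\Gamma$ be either the group of all dilations or the group generated by $x\mapsto e^Lx$. Put $M=(\mathbb R^n\setminus\{0\})/\Gamma$. Thus $M=S$, or $M=(\mathbb R/L\mathbb Z)\times S$ with coordinate $t=\log r$. We use the normalized surface measure $\nu$ on $S$, and $dt\,d\nu$ on the product.

Define the differential operator $A(z)$ on $M$ by
$$(-\Delta)^m(r^{z-\sigma}\phi)=r^{z-\sigma-2m}A(z)\phi.$$
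It multiplies $e^{i\eta t}Y_k$ by $P_k(z+i\eta)$; only $\eta=0$ occurs if $M=S$. Hence $A=A(0)$ is positive and elliptic of order $2m$. We give $H=H^m(M)$ the inner product $\langle\phi,\psi\rangle_H=\langle A\phi,\psi\rangle$.

The operator $C(z)=A^{-1}A(z)-I$ is polynomial in $z$ and diagonal, with eigenvalues $O((1+k+|\eta|)^{-1})$. So it is compact on $H$. Also $C(0)=0$ and $C(z)^*=C(-\bar z)$.

An *obstacle* is a closed $\Gamma$-invariant set $F\subset\mathbb R^n$ containing $0$. Let $H_F\subset H$ be the closure of the smooth functions that vanish near the image of $F\setminus\{0\}$. Let $\Pi_F$ be the orthogonal projection onto $H_F$.

We call $z$ an *exponent* of $F$ if $r^{z-\sigma}\phi$ is $m$-harmonic off $F$ for some $0\ne\phi\in H_F$. Equivalently, $I+\Pi_FC(z)$ has a nontrivial kernel.

We will use the Hardy–Rellich inequalities
$$\big\||x|^{l-m}\nabla^lw\big\|_2\le C\|\nabla^mw\|_2\qquad(0\le l\le m,\ n>2m).\tag{5}$$

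The first lemma uses a dual singular solution, as in the Maz'ya–Plamenevskii formulas for asymptotic coefficients.

**Lemma 1.** Let $z$ be an exponent of $F$ with $a=\operatorname{Re}z>0$. Let $\Omega$ be bounded and open with $\Omega\cap B_1=B_1\setminus F$. Then for some $f\ge0$ the solution of (1) satisfies $u^*(r)\ge cr^{a-\sigma}$ for all small $r$.

*Proof.* On $H_F$ the operators $I+\Pi_FC(z)$ and $I+\Pi_FC(-\bar z)$ are adjoint. By the Fredholm alternative, $-\bar z$ is an exponent. Let $W=r^{-\bar z-\sigma}\phi$ be a corresponding solution.

Write $\mathcal E(u,v)=\int\nabla^mu\cdot\nabla^mv$. Fix $\chi\in C_0^\infty(B_1)$ equal to $1$ on $B_{1/2}$, and put $\chi_r=\chi(\cdot/r)$. For $\varphi\in C_0^\infty(\Omega)$,
$$\mathcal E(\chi W,\varphi)=\mathcal E(\chi W,\varphi)-\mathcal E(W,\chi\varphi).$$
The right side is an integral over $B_1\setminus B_{1/2}$, so it is bounded by $C\|\varphi\|_{H^m}$. Hence it equals $\mathcal E(w,\varphi)$ for some $w\in H_0^m(\Omega)$.

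The function $\zeta=\chi W-w$ is $m$-harmonic in $\Omega$. It is not zero, because $|x|^{-m}w\in L^2$ by (5), whereas $|x|^{-m}\chi W\notin L^2$. Choose $0\le f\in C_0^\infty(\Omega)$ with $\int f\zeta\ne0$.

For small $r$ we have $(1-\chi_r)\zeta\in H_0^m(\Omega)$ and $\mathcal E((1-\chi_r)u,\zeta)=0$. Therefore
$$\int f\zeta=\mathcal E(u,(1-\chi_r)\zeta)-\mathcal E((1-\chi_r)u,\zeta).$$
The integrands cancel outside $B_r\setminus B_{r/2}$. Thus $|\int f\zeta|\le C[u]_r[\zeta]_r$, where
$$[v]_r=\sum_{l\le m}r^{l-m}\|\nabla^lv\|_{L^2(B_r\setminus B_{r/2})}.$$
Homogeneity and (5) give $[\zeta]_r\le Cr^{-a}$. The boundary Caccioppoli inequality, which holds for $H^m_0$ solutions in any open set, gives
$$[u]_r\le Cr^{-m}\|u\|_{L^2(B_{2r}\setminus B_{r/4})}\le Cr^\sigma u^*(r).$$
The claim follows. ∎

**Lemma 2.** Let orthogonal projections $\Pi_N$ on $H$ converge in the weak operator topology to an operator $\Pi$. If $I+\Pi C(z_0)$ has a nontrivial kernel, then for large $N$ so does $I+\Pi_NC(z_N)$, for some $z_N\to z_0$.

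*Proof.* Let $D$ be the compact diagonal operator with eigenvalues $(1+k+|\eta|)^{-1/2}$. Then $C(z)=DE(z)D$, where $E(z)$ is bounded and polynomial in $z$. Put
$$T(z)=I+D\Pi DE(z),\qquad T_N(z)=I+D\Pi_NDE(z).$$
For bounded operators, $I+XY$ is injective if and only if $I+YX$ is. So it suffices to argue with $T$ and $T_N$.

Since $D$ is compact, $T_N\to T$ in norm, locally uniformly in $z$. Since $T(0)=I$, the analytic Fredholm theorem shows that $T$ is invertible off a discrete set. Hence on any sufficiently small circle about $z_0$, the inverses $T_N^{-1}$ exist and are uniformly bounded for large $N$.

Suppose $T_N$ were invertible throughout the enclosed disc for infinitely many $N$. The maximum principle would then bound $T_N(z_0)^{-1}$ uniformly along these $N$. This is impossible, because $T_N(z_0)g\to0$ for a nonzero $g\in\ker T(z_0)$. Finally, $T_N-I$ is compact, so a noninvertible $T_N(z)$ has a nontrivial kernel. ∎

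## 3. Replacing a potential by holes

In this section $X=M$, with $A$ and $H$ as above, or $X=\mathbb R^n$, with $A=(-\Delta)^m$ and $H=\dot H^m$. In each case $S\subset X$ as the set $r=1$, and we regard $\nu$ as a measure on $X$.

Put $\beta=\dim X-2m$ and assume $\beta>0$. Note that $\beta<n-1$. For compact $K\subset X$, let $\Pi_K$ be the orthogonal projection onto the closure of $C_0^\infty(X\setminus K)$.

**Lemma 3.** Let $V>0$. For small $\varepsilon$ there are finite unions $K_\varepsilon$ of disjoint closed balls of radius $\varepsilon$, centred on $S$, with the following property. If $g\in C_0^\infty(X)$, and $v\in H$ is continuous and satisfies
$$Av+Vv\nu=Ag,\tag{6}$$
then $\Pi_{K_\varepsilon}g\rightharpoonup v$ in $H$ as $\varepsilon\to0$.

*Proof.* Write $|x-y|$ for the distance in $X$. The kernel $G$ of $A^{-1}$ satisfies the standard bounds
$$|\nabla_x^l\nabla_y^{l'}G(x,y)|\le C|x-y|^{-\beta-l-l'}.$$

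*One ball.* Let $w_p$ be the element of least norm in $H$ that equals $1$ on $B(p,\varepsilon)$. By symmetry, $c_\varepsilon=\|w_p\|_H^2$ does not depend on $p$. Let $\chi_p$ be a standard cutoff, equal to $1$ on this ball and supported in $B(p,2\varepsilon)$. Comparison with $\chi_p$ and the Sobolev inequality give $c_\varepsilon\asymp\varepsilon^\beta$.

The function $w_p$ is orthogonal to all functions vanishing on the ball. So $\mu_p=Aw_p$ is supported in the closed ball and $\mu_p(\chi_p)=c_\varepsilon$. Applying Cauchy–Schwarz to $w_p$ and $\chi_p(\varphi-\varphi(p))$ gives
$$|\mu_p(\varphi)-c_\varepsilon\varphi(p)|\le Cc_\varepsilon\max_{1\le l\le m}\varepsilon^l\sup_{B(p,2\varepsilon)}|\nabla^l\varphi|.\tag{7}$$
Take $\varphi=\nabla_x^lG(x,\cdot)$. For $|x-p|\ge4\varepsilon$ and $0\le l\le m$ we obtain
$$|\nabla^l(w_p-c_\varepsilon G(\cdot,p))(x)|\le Cc_\varepsilon\,\varepsilon\,|x-p|^{-\beta-l-1}.\tag{8}$$

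*Many balls.* Let $N=\lfloor V/c_\varepsilon\rfloor$. Choose $p_1,\dots,p_N\in S$ with mutual distances at least $\delta=c_0N^{-1/(n-1)}$ and with empirical measures converging to $\nu$. The centres of an equal-area partition as in [5, Theorem 2] will do. Since $\varepsilon\asymp N^{-1/\beta}$, we have $\varepsilon/\delta\to0$. Let $K_\varepsilon=\bigcup_i\overline{B(p_i,\varepsilon)}$.

For $x\in B(p_i,2\varepsilon)$ and $\rho>0$, the separation of the points gives
$$\frac1N\sum_{j\ne i,\ |x-p_j|<\rho}|x-p_j|^{-\beta}\le C\rho^{\,n-1-\beta}.\tag{9}$$

Put
$$h=\sum_jv(p_j)w_{p_j},\qquad e_i=g-v(p_i)-\sum_{j\ne i}v(p_j)w_{p_j}.$$
By (6), $g-v=V\int G(\cdot,y)v(y)\,d\nu(y)$. By (8) and (9), on $B(p_i,2\varepsilon)$ the sum in $e_i$ equals
$$c_\varepsilon\sum_{j\neq i}v(p_j)G(\cdot,p_j)+O(\varepsilon/\delta).$$
This is a Riemann sum for that integral, and it converges uniformly in $x$ and $i$. Indeed, (9) controls the part near the diagonal, and $G$ is uniformly continuous away from it.

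Hence $\max_i\sup_{B(p_i,2\varepsilon)}|e_i|\to0$. Also (8) and (9) give $\varepsilon^l|\nabla^le_i|\le C\varepsilon/\delta$ on that ball for $1\le l\le m$. So $e=\sum_i\chi_{p_i}e_i$ satisfies
$$\|e\|_H^2=N\varepsilon^\beta\,o(1)\to0.$$

The function $g-h-e$ vanishes on the smooth set $K_\varepsilon$, so it is fixed by $\Pi_{K_\varepsilon}$. Also $\Pi_{K_\varepsilon}h=0$. Thus $\Pi_{K_\varepsilon}g=g-h+o(1)$ in $H$. For $\varphi\in C_0^\infty(X)$, (7) gives
$$\langle h,\varphi\rangle_H\to V\int v\bar\varphi\,d\nu=\langle g-v,\varphi\rangle_H.$$
Since $\Pi_{K_\varepsilon}g$ is bounded in $H$, the lemma follows. ∎

**Lemma 4.** Let $\dim M>2m$. Suppose $A(z_0)\phi+V\phi\nu=0$ for some $V>0$ and $0\ne\phi\in H$. Then the obstacles whose images in $M$ are the sets $K_\varepsilon$ have exponents converging to $z_0$.

*Proof.* The operator $\Pi=(A+V\nu)^{-1}A$ is bounded on $H$. If $g=e^{i\eta t}Y_k$, then $\Pi g$ is $Y_k$ times an $H^m$ function of $t$, so it is continuous. Such $g$ span a dense subspace, so $\Pi_{K_\varepsilon}\to\Pi$ weakly by Lemma 3. Now
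$$I+\Pi C(z)=(A+V\nu)^{-1}(A(z)+V\nu),$$
and Lemma 2 applies. ∎

## 4. Conical points

### Proof of Theorem A

Here $M=S$. For $z=a+i\xi$ with $0<a\le\sigma$ and $\xi>0$, formula (4) gives $P_k(z)=|P_k(z)|e^{-i\Phi_k(z)}\neq0$, where
$$\Phi_k(z)=\sum_{j=0}^{m-1}\arctan\frac{2a\xi}{(\sigma+2j+k)^2-a^2+\xi^2}.$$
This is increasing in $a$, and the radial mode is strictly extremal:
$$0<\Phi_k<\Phi_0\qquad(k\ge1).$$
The subtraction formula for $\arctan$ shows that $\Phi_0(\sigma+i\xi)$ is the sum in (3). Define
$$a_*=\max\Big\{a\in(0,\sigma]:\ \sup_{\xi>0}\Phi_0(a+i\xi)\le\pi\Big\},\qquad\kappa=\sigma-a_*.\tag{10}$$
The set is relatively closed and contains all small $a$. We have $\kappa=0$ exactly when $\Theta\le\pi$.

**Upper bounds.** Let $F$ be the complement of the cone over $\omega$. We claim that $F$ has no exponent $z=a+i\xi$ with $0\le a\le a_*$.

Suppose it has one. By conjugation we may take $\xi\ge0$. Expand the eigenfunction in spherical harmonics, $\phi=\sum\phi_k$. Testing the equation with $\phi$ gives
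$$\sum_{k\ge0}P_k(z)\|\phi_k\|_{L^2(S)}^2=0.$$
If $a\xi=0$, then $P_0(z)\ge0$ and $P_k(z)>0$ for $k\ge1$. Otherwise $0<\Phi_k<\Phi_0\le\pi$, so $\operatorname{Im}P_0(z)\le0$ and $\operatorname{Im}P_k(z)<0$ for $k\ge1$. In both cases $\phi$ is constant. Since it vanishes on the open set $S\setminus\overline\omega$, it is zero. This proves the claim.

We now use Kondrat'ev's theorem [6] (see also [8, Chapter 1]). In our notation it says: if $\omega$ is smooth and there is no exponent with $0\le\operatorname{Re}z\le b$, then every solution of (1) is $O(|x|^{b-\sigma+\alpha})$ at the vertex, for some $\alpha>0$ depending only on the cone and $b$. Taking $b=a_*$ proves the upper bounds in both parts.

**Counterexamples.** Let $\Theta>\pi$. Then $s\ge5$, as shown below, so $\dim S>2m$. Given $\kappa'<\kappa$, choose $a\in(a_*,\sigma)$ with $\sigma-a>\kappa'$.

The continuous function $\xi\mapsto\Phi_0(a+i\xi)$ exceeds $\pi$ somewhere and tends to $0$ at infinity. So there is $z_0$ with $\operatorname{Re}z_0=a$ and $\Phi_0(z_0)=\pi$. Then
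$$V:=-P_0(z_0)>0,$$
and $\phi=1$ solves $A(z_0)\phi+V\phi=0$.

By Lemma 4, for small $\varepsilon$ the cone over $K_\varepsilon$ has an exponent $z$ with $0<\operatorname{Re}z<\sigma-\kappa'$. The set $\omega=S\setminus K_\varepsilon$ is the sphere with finitely many disjoint caps removed, so it is a smooth domain. Truncate the cone over $\omega$ smoothly outside $B_1$ and apply Lemma 1. ∎

### Proof of the Corollary

The sum in (3) increases with $s$ for fixed $m$, and with $m$ for fixed $s$. For $s=4$ it telescopes to
$$\arctan\frac{2m}\xi+\arctan\frac{2m+2}\xi-\arctan\frac2\xi<\pi.$$
So $\Theta>\pi$ forces $s\ge5$.

Evaluating the sum at $\xi=6$, and at $\xi=9$ in the last column, gives the following lower bounds. All exceed $\pi$.

| $m$ | 3 | 4 | 5 | 6 | 7 | 9 | 13 | 29 |
|---|---|---|---|---|---|---|---|---|
| $s$ | 25 | 14 | 10 | 9 | 8 | 7 | 6 | 5 |
| sum $>$ | 3.144 | 3.21 | 3.142 | 3.22 | 3.21 | 3.21 | 3.16 | 3.146 |

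For $m=3$,
$$\operatorname{Im}P_0(\sigma+i\xi)=-s\xi\big(3\xi^4-(s^2-12s-40)\xi^2+8(s+2)(s+4)\big).$$
When $s=24$ the bracket is $3\xi^4-248\xi^2+5824$, which is always positive. So $\Phi_0$ never reaches $\pi$, and $s_3=25$.

Finally, the $j$-th term of $\Phi_0(a+i\xi)$ has supremum $\arcsin\frac a{\sigma+2j}$ over $\xi$, and the terms decrease in $j$. Hence
$$\sigma\sin\frac\pi m\le a_*\le(\sigma+2m-2)\sin\frac\pi m,$$
which gives the asymptotics of $\kappa$. ∎

## 5. Lipschitz domains

For $m=2$ we always have $\Theta\le\pi$, so cones cannot give counterexamples. We use a discrete dilation group instead.

Let $\mathcal U(r)=\int_S|re-\theta|^{-s}\,d\nu(\theta)$, where $|e|=1$. Then $(-\Delta)^m\mathcal U(|x|)$ is a positive multiple of $\nu$. Also $\mathcal U(0)=1$ and $\mathcal U(1/r)=r^s\mathcal U(r)$.

Pizzetti's formula gives $\mathcal U(r)={}_2F_1(\sigma,1-m;n/2;r^2)$ for $r\le1$. The Chu–Vandermonde identity then yields, in agreement with [9],
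$$\frac1{\mathcal U(1)}=\prod_{j=0}^{m-2}\frac{n+2j}{2m+2j}.\tag{11}$$
This increases with $n$ and equals $n/4$ for $m=2$. Along $n=2m+3$ it equals $33/16$ at $m=3$, and the ratio of consecutive values is $\frac{(4m+1)(4m+3)}{4(2m-1)(2m+3)}>1$. Hence
$$\mathcal U(1)<\tfrac12\quad\text{if } m=2,\ n\ge9,\ \text{ or } m\ge3,\ n\ge2m+3.\tag{12}$$

**Lemma 5.** If $\mathcal U(1)<1/2$, then for large $L$ some obstacle invariant under $x\mapsto e^Lx$ has an exponent with $0<\operatorname{Re}z<\sigma$.

*Proof.* The function $g(t)=e^{\sigma t}\mathcal U(e^t)=e^{-\sigma|t|}\mathcal U(e^{-|t|})$ satisfies $P_0(\partial_t)g=c\,\delta_0$ with $c>0$. Choose $q\in(0,1)$ with $q/(1+q)>\mathcal U(1)$, and put
$$z_0=\sigma+\frac{\log q+i\pi}L,\qquad\phi(t)=\sum_{k\in\mathbb Z}e^{-z_0(t+kL)}g(t+kL).$$
For large $L$ we have $0<\operatorname{Re}z_0<\sigma$. So the series converges in $H$, and $A(z_0)\phi=c\nu$. As $L\to\infty$,
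$$\phi(0)=\mathcal U(1)+\sum_{k\ge1}\big[(-q)^k+(-q)^{-k}e^{-2\sigma kL}\big]\mathcal U(e^{-kL})\longrightarrow\mathcal U(1)-\frac q{1+q}<0.$$
For large $L$, apply Lemma 4 with $V=-c/\phi(0)>0$. ∎

The next lemma turns any obstacle into a Lipschitz one, at the cost of one dimension.

**Lemma 6.** Let $F\subset\mathbb R^n$ be an obstacle with an exponent $z$, where $\operatorname{Re}z>0$. Then there are Lipschitz functions $h$ on $\mathbb R^n$ whose subgraphs $\{(x,y):y\le h(x)\}$ are $\Gamma$-invariant obstacles in $\mathbb R^{n+1}$ with exponents arbitrarily close to $z+\frac12$.

*Proof. Step 1: the cylinder.* Let $U=r^{z-\sigma}\phi$ be the solution associated with $z$. Since $[U]_r\le Cr^{\operatorname{Re}z}$, the function $U$ is locally an $H^m$ limit of smooth functions vanishing near $F$, including near the origin. Regard $U$ as a function of $(x,y)$. Raising the dimension replaces $\sigma$ by $\sigma+\frac12$. So $z+\frac12$ is an exponent of $F\times\mathbb R$.

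*Step 2: cutting off the top.* Let $F_R=\{(x,y):x\in F,\ y\le R|x|\}$. The spaces $H_{F_R}$ decrease in $R$ and contain $H_{F\times\mathbb R}$. We claim that this is their intersection.

Let $\psi$ lie in the intersection. Put $\eta_\delta=\eta\big(|x|/(\delta|(x,y)|)\big)$, where $\eta$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. For large $R$, the sets $F_R$ and $F\times\mathbb R$ agree near the support of $\eta_\delta$ in the quotient. So $\eta_\delta\psi\in H_{F\times\mathbb R}$.

We have $|\nabla^l\eta_\delta|\le C|x|^{-l}$. Inequality (5) in the variable $x$ and dominated convergence give $\eta_\delta\psi\to\psi$ as $\delta\to0$. This proves the claim.

Hence $\Pi_{F_R}\to\Pi_{F\times\mathbb R}$ strongly. By Lemma 2 we can fix $R$ so that $F_R$ has an exponent close to $z+\frac12$.

*Step 3: tilting the sides.* For $\Lambda>R$ put
$$h_\Lambda(x)=\sup_{p\in F}\big(R|p|-\Lambda|x-p|\big).$$
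This function is $\Lambda$-Lipschitz, and its subgraph is $\Gamma$-invariant. It equals $R|x|$ on $F$, and
$$h_\Lambda(x)\le R|x|-(\Lambda-R)\operatorname{dist}(x,F).$$
So the subgraphs decrease to $F_R$ as $\Lambda\to\infty$.

By compactness of the quotient, a smooth function vanishing near $F_R$ vanishes near the subgraph for large $\Lambda$. Thus the corresponding projections converge strongly to $\Pi_{F_R}$. Apply Lemma 2 again. ∎

**Proof of Theorem B.** By (12), Lemma 5 applies in dimension $n-1$. Lemma 6 then gives a Lipschitz subgraph in $\mathbb R^n$ with an exponent satisfying $0<\operatorname{Re}z<(n-2m)/2$. Apply Lemma 1 to the bounded Lipschitz domain
$$\Omega=\{(x,y):|x|<1,\ h_\Lambda(x)<y<\Lambda+1\}.$$
If $\Theta(m,n-1)>\pi$, start instead from the conical obstacle of Section 4. Then $h_\Lambda$ is homogeneous of degree one. ∎

## 6. The Wiener test in dimension eight

Let $m=2$, $n=8$ and $H=\dot H^2(\mathbb R^8)$. Fix $g\in C_0^\infty$ equal to $1$ on $B_2$. For compact $K\subset\{\frac12<|x|<2\}$, the capacitary potential is $U_K=g-\Pi_Kg$, and $\operatorname{cap}_2K=\|U_K\|_H^2$. On the subspace of functions biharmonic in $B_{1/2}$, evaluation at $0$ is a bounded functional.

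**Step 1: almost exact sign reversal.** By (11), $\mathcal U(1)=\frac12$. For $\tau\in(0,1)$, the function $v=g-2\tau\,\mathcal U(|x|)$ equals $1-\tau$ on $S$. It therefore satisfies (6) with some $V>0$. Lemma 3 gives $U_{K_\varepsilon}(0)\to2\tau$.

So there are finite unions $K_j\subset\{\frac12<|x|<2\}$ of disjoint closed balls with
$$1-U_{K_j}(0)<-(1-4^{-j}),\qquad j\ge1.\tag{13}$$
Since $U_{K_j}(0)>1$, we have $\operatorname{cap}_2K_j\ge c>0$ uniformly in $j$.

**Step 2: inserting a small copy.** This step is due to Li [9]; we include the proof. Let $u$ solve (1) in a bounded open set $D\ni0$. Let $u^r$ solve it in $D\setminus rK$ with the same $f$, which vanishes near $0$. Then $u^r$ is the orthogonal projection of $u$ onto $H_0^2(D\setminus rK)$.

Let $\Pi^r$ be the projection onto $H_0^2(r^{-1}D\setminus K)$. Rescaling gives
$$(u-u^r)(r\,\cdot)=(I-\Pi^r)\big[g\,u(r\,\cdot)\big].$$
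As $r\to0$, $\Pi^r\to\Pi_K$ strongly and $g\,u(r\,\cdot)\to u(0)g$ in $H$. So the left side tends to $u(0)U_K$ in $H$. Consequently
$$u^r\to u\ \text{ in }H,\qquad u^r(0)\to(1-U_K(0))\,u(0).\tag{14}$$
By interior estimates, $u^r\to u$ also pointwise in $D\setminus\{0\}$.

**Step 3: iteration.** Take $u_0\in C_0^\infty(B_1)$ equal to $1$ on $B_{3/4}$, and let $f=\Delta^2u_0$. Put $D_0=B_1$ and $D_j=D_{j-1}\setminus r_jK_j$, and let $u_j$ be the solution in $D_j$.

Note that $\prod_{i\le j}(1-4^{-i})>\frac23$ for all $j$. Using (13) and (14), we choose inductively radii $r_j<\frac14$ and then points $x_j\neq0$ such that $4r_{j+1}<|x_j|<r_j/4$ and
$$(-1)^ju_j(0)\ge\prod_{i=1}^j(1-4^{-i}),\qquad(-1)^iu_j(x_i)>\tfrac23\quad(1\le i\le j).$$
Taking $r_j$ small gives the first inequality and preserves the finitely many earlier strict inequalities. Continuity of $u_j$ at $0$ then provides $x_j$.

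Let $\Omega=B_1\setminus\big(\{0\}\cup\bigcup_jr_jK_j\big)$. This is a connected open set containing all the $x_i$. Cutting off near the origin and using (5) shows that $\bigcap_jH_0^2(D_j)=H_0^2(\Omega)$. So $u_j$ converges in $H$ to the solution $u$ in $\Omega$, and
$$(-1)^iu(x_i)\ge\tfrac23\quad\text{for all }i,\qquad x_i\to0.$$

On each of the disjoint intervals $2r_j<\rho<4r_j$ we have $\operatorname{cap}_2(\overline{B_\rho}\setminus\Omega)\ge cr_j^4$. Each interval therefore contributes a fixed positive amount to the integral in (2), which diverges. This proves Theorem C. ∎
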